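\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Thm}[Prop]{Theorem}
\theoremstyle{remark}
\newtheorem{Ex}[Prop]{Example}
\numberwithin{equation}{section}

\newcommand{\de}{{\rm d}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\jp}{\langle\pi\rangle}

\begin{document}

\title[Quantitative non-arithmeticity]{Quantitative non-arithmeticity and spectral gap for Zariski dense subsemigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the failure of multiplicativity of the complex Jordan projection on a Zariski dense subsemigroup of a real reductive group. We show that products of boundedly many defects fill any compact part of the identity component of their range, at exponential speed, and that the limit law of a random defect has power Fourier decay. We also obtain a uniform spectral gap for transfer operators twisted by representations of the minimal Levi subgroup, without assuming the group to be split.
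\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be the group of real points of a connected reductive $\mathbb R$-group ${\bf G}$, and $S$ that of its derived group. Fix a maximal split torus, with Lie algebra $\mathfrak a$ and centralizer $Z$ in $G$, and a minimal parabolic subgroup $P=ZU$, with unipotent radical $U$ and open Weyl chamber $\mathfrak a^{++}$. Fix also a maximal compact subgroup $K$ whose Cartan involution is $-1$ on $\mathfrak a$. Then $Z=M\times\exp\mathfrak a$, where $M=Z\cap K$.

An element $g$ of $G$ is loxodromic when it is conjugate to some $me^H$ with $m\in M$ and $H\in\mathfrak a^{++}$. The class of $me^H$ in $Z/[Z,Z]$ depends only on $g$ and is written $\lambda(g)$. Call a pair $(g,h)$ \emph{admissible} if $g$, $h$ and $gh$ are loxodromic. Its \emph{defect}
$$D(g,h)=\lambda(gh)\lambda(g)^{-1}\lambda(h)^{-1}$$
lies in $B=(Z\cap S)/[Z,Z]$, an Abelian Lie group with finitely many components. We equip $B$ with an invariant Riemannian distance and denote its identity component by $B^\circ$. For a subsemigroup $\Gamma\subset G$, let $\mathcal D_\Gamma$ be the set of defects of admissible pairs in $\Gamma$.

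Suppose $\Gamma$ is Zariski dense. The non-arithmeticity of its real Jordan projections is a theorem of Benoist \cite{Be}, recently reproved by Oh and Sarkar \cite{OS}. It was extended to real defects by Quint \cite{Q}, and to the map $\lambda$ by Guivarc'h and Raugi \cite{GR}. Grama, Quint and Xiao \cite{GQX1} unified these statements, with a view to the local limit theorem of \cite{GQX2}: the closed subgroup generated by $\mathcal D_\Gamma$ contains $B^\circ$. Their theorem bounds neither the number of defects needed to approximate a given element nor the length of the words involved. Our first result does both.

\begin{Thm}\label{generation}
Let $\Gamma\subset G$ be a Zariski dense subsemigroup, $F$ any set generating it, and $Q\subset B^\circ$ a compact set. There exist $N\geq1$ and $c>0$ with the following properties.

{\rm(i)} Every element of $Q$ is a product of $N$ elements of $\overline{\mathcal D_\Gamma}$.

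{\rm(ii)} For all large $n$ and all $z\in Q$, there are admissible pairs $(g_j,h_j)$ of words of length $n$ in $F$ such that
$$d\big(z,D(g_1,h_1)\cdots D(g_N,h_N)\big)\leq e^{-cn}.$$
\end{Thm}

When $F$ is finite there are at most $|F|^{2nN}$ such products, so no rate faster than exponential is possible if $\dim B>0$ and $Q$ has interior. Moreover, $N$ has to depend on $\Gamma$ and $Q$, and $B^\circ$ cannot be replaced by $B$ (Example \ref{sharp}).

The theorem is a consequence of a statement on random pairs. From now on, $\mu$ is a Borel probability measure on $G$ whose support generates a Zariski dense subsemigroup and which has a finite exponential moment.

\begin{Thm}\label{decay}
There exist a probability measure $\omega$ on $B$ and $c,C>0$ with the following properties.

{\rm(i)} For each $n$, two independent elements $g,h$ with law $\mu^{*n}$ can be coupled with an element $z$ with law $\omega$ so that, with probability at least $1-Ce^{-cn}$, the pair $(g,h)$ is admissible and $d(D(g,h),z)\leq e^{-cn}$.

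{\rm(ii)} For every unitary character $\chi$ of $B$,
$$0\leq\widehat\omega(\chi)\leq C(1+\|\de\chi\|)^{-c}.$$
In particular, for every $k$, all large convolution powers of $\omega$ have a density of class $C^k$.
\end{Thm}

The underlying estimate does not require passing to the Abelianization of $Z$. Let $\mathfrak s_0$ be the sum of the noncompact simple ideals of the Lie algebra $\mathfrak g$ of $G$, and $\mathfrak z_0$ its intersection with the Lie algebra $\mathfrak z$ of $Z$. For an irreducible unitary representation $(\pi,V_\pi)$ of $Z$, which is necessarily finite-dimensional, set
$$|\pi|=\|\de\pi_{|\mathfrak z_0}\|,\qquad \jp=2+|\pi|.$$
Let $\mathfrak u^-$ be the Lie algebra of the unipotent group $U^-$ opposite to $U$. Given $0<\gamma\leq1$, let $\mathcal H_\pi$ be the space of continuous maps $f:G\to V_\pi$ with $f(gzu)=\pi(z)^{-1}f(g)$ for $z\in Z$, $u\in U$, and
$$[f]=\sup_{k\in K,\ 0\neq Y\in\mathfrak u^-}\frac{|f(ke^Y)-f(k)|}{|Y|^\gamma}<\infty .$$
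These are the $\gamma$-H\"older sections of a vector bundle over $G/P$. We use the norm $\|f\|_\pi=\|f\|_\infty+\jp^{-\gamma}[f]$. Let $\sigma$ be the Iwasawa cocycle, defined by $gk\in Ke^{\sigma(g,kP)}U$. For $\varpi\in\mathfrak a^*$, put
$$\mathcal L_{\pi,\varpi}f(x)=\int_Ge^{\varpi(\sigma(g,xP))}f(gx)\,\de\mu(g).$$

\begin{Thm}\label{gap}
For every small enough $\gamma>0$ and every $r>0$, there exist $c,C>0$ such that, for all irreducible unitary representations $\pi$ of $Z$ with $|\pi|\geq r$, all $\varpi\in\mathfrak a^*$ with $|\varpi|\leq c$ and all $n\geq0$,
$$\|\mathcal L_{\pi,\varpi}^n\|_{\mathcal H_\pi\to\mathcal H_\pi}\leq C\jp e^{-cn}.$$
\end{Thm}

The closest earlier result is the uniform spectral gap of Li \cite{Li}. It concerns the case where ${\bf G}$ is split semisimple and $\pi$ is trivial on $M$, and its proof relies on discretized sum-product estimates. For Gibbs measures on limit sets, related bounds were obtained by Sarkar and Winter \cite{SW} for convex cocompact subgroups of ${\rm SO}(n,1)$, with representations of $M$, and by Chow and Sarkar \cite{CS} for the translation flows of Anosov subgroups. Theorem \ref{gap} says nothing when $|\pi|=0$, in which case there may be no gap.

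\begin{Ex}
Take for $G$ the real group ${\rm SL}_2(\mathbb C)$. Then $Z=B=\mathbb C^\star$ and $\lambda(g)$ is the dominant eigenvalue of $g$. By Theorem \ref{generation}, every number in a given compact annulus is a product of a fixed number of limits of ratios $\lambda(gh)/(\lambda(g)\lambda(h))$. Theorem \ref{gap} gives one spectral gap for all the characters $z\mapsto|z|^{ib}(z/|z|)^l$ with $b\in\mathbb R$, $l\in\mathbb Z$ and $|b|+|l|\geq1$.
\end{Ex}

All three theorems come from Proposition \ref{kernel}, which bounds an integral operator built from the Bruhat decomposition. After inserting a random word of length about $\log|\pi|$, the kernel of this operator is close to the exponential of a bilinear form (Section \ref{secexpansion}). The two variables of this form satisfy exact affine recursions, to which an elementary Fourier estimate applies (Section \ref{secaffine}). The main theorem of \cite{GQX1} is not used.

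\section{Random flags}

This section gathers the classical results that we need and introduces coordinates for random flags. Unless stated otherwise, $c$ and $C$ are positive constants which may change from line to line and depend only on $G$ and $\mu$. They never depend on $\pi$.

\subsection{Notation and classical results}
Let $\Pi$ be the set of simple restricted roots and $\mathfrak g_\beta$ the restricted root spaces. We assume $\Pi\neq\emptyset$, since otherwise the theorems are trivial. We give $\mathfrak g$ a $K$-invariant scalar product for which ${\rm ad}\,\mathfrak a$ is symmetric and $\mathfrak a$ is orthogonal to the Lie algebra of $K$. Let $\|g\|$ be the larger of the norms of $g$ and $g^{-1}$ in a fixed faithful representation containing the adjoint one. The moment assumption means that $\int\|g\|^\varepsilon\de\mu<\infty$ for some $\varepsilon>0$.

Put $P^-=ZU^-$ and let $\xi_0,\eta_0$ be the base points of $G/P$ and $G/P^-$. We give $G/P$ a $K$-invariant Riemannian distance. The Cartan decomposition is written $w=ke^{\kappa(w)}\ell$, with measurable choices of $k,\ell\in K$. On the open set $U^-ZU$ we define $\delta(u^-zu)=z$, so that
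$$\delta(u^-z'gzu)=z'\delta(g)z\qquad(u^-\in U^-,\ z,z'\in Z,\ u\in U).$$

The following facts are due to Furstenberg, Guivarc'h and Raugi, Goldsheid and Margulis, Le Page, and Guivarc'h. See \cite[Chap. 10, 13 and 14]{BQ}.

\begin{itemize}
\item[(F1)] There is a unique $\mu$-stationary probability measure $\nu$ on $G/P$. If $h_1,h_2,\ldots$ are independent with law $\mu$, there is a measurable function $\xi(h_1,h_2,\ldots)$, with law $\nu$, which almost surely equals $h_1\xi(h_2,h_3,\ldots)$.
\item[(F2)] There is $\sigma_\mu\in\mathfrak a^{++}$ such that, for every $\varepsilon>0$, the $\mu^{*n}$-measures of the sets $\{w:|\kappa(w)-n\sigma_\mu|>\varepsilon n\}$ and $\{w:|\sigma(w,\xi)-n\sigma_\mu|>\varepsilon n\}$ decay exponentially in $n$, uniformly in $\xi$.
\item[(F3)] For every small $\gamma>0$, there are $c,C>0$ such that, for all $n,\xi,\xi'$, one has $\int d(w\xi,w\xi')^\gamma\de\mu^{*n}(w)\leq Ce^{-cn}d(\xi,\xi')^\gamma$.
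\item[(F4)] If an irreducible real algebraic representation of $G$ has a $P$-invariant line $\mathbb Rv_0$, then for some $a>0$ the integrals $\int(|gv_0|/|\varphi(gv_0)|)^a\de\nu(g\xi_0)$ are bounded uniformly over linear forms $\varphi$ of norm $1$.
\end{itemize}

They also apply to the image $\check\mu$ of $\mu$ under inversion, with $P^-$ and $-\mathfrak a^{++}$ in place of $P$ and $\mathfrak a^{++}$. We denote by $\check\nu$ the $\check\mu$-stationary measure on $G/P^-$.

\subsection{Coordinates}
Set $E^\pm=\bigoplus_{\alpha\in\Pi}\mathfrak g_{\pm\alpha}$. For $X$ in the Lie algebra $\mathfrak u$ of $U$ and $Y\in\mathfrak u^-$, let $\overline X=\sum X_\alpha$ and $\overline Y=\sum Y_{-\alpha}$ be their components in $E^+$ and $E^-$.

\begin{Lem}\label{coordinates}
There are $a,C>0$ such that the following holds. Let $\ell\in K$ and let $\xi$ have law $\nu$. Almost surely $\ell\xi=e^Y\xi_0$ for a unique $Y\in\mathfrak u^-$. For all $L,r>0$, $s\in\mathbb R$ and all unit vectors ${\bf e}\in E^-$,
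$$\PP(|Y|>L)\leq CL^{-a},\qquad\PP(|\langle{\bf e},\overline Y\rangle-s|\leq r)\leq Cr^a.$$
If $k\in K$ and $\eta$ has law $\check\nu$, the same holds for the element $X\in\mathfrak u$ defined by $k^{-1}\eta=e^{-X}\eta_0$.
\end{Lem}

\begin{proof}
Let $v_0$ be a unit vector of the line $\bigwedge^{\dim\mathfrak u}\mathfrak u\subset\bigwedge^{\dim\mathfrak u}\mathfrak g$. The stabilizer of this line is $P$, so $v_0$ generates an irreducible representation and $Y\mapsto Yv_0$ is injective on $\mathfrak u^-$. By the Bruhat decomposition, $g\xi_0\in U^-\xi_0$ if and only if $\langle gv_0,v_0\rangle\neq0$. Hence $Y$ exists almost surely, by (F4).

The vector $v=e^Yv_0$ satisfies $\langle v,v_0\rangle=1$, so (F4) bounds a small moment of $|v|$, uniformly in $\ell$. Grade $\mathfrak u^-$ and the representation by the height of roots, with $v_0$ in degree $0$. The component of $v$ of degree $j$ is $Y^{(j)}v_0$ plus a polynomial in $Y^{(1)},\ldots,Y^{(j-1)}$. By induction $|Y|\leq C|v|^C$, which gives the first bound.

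The component of degree $1$ is $\overline Yv_0$. Thus $\langle{\bf e},\overline Y\rangle-s=\varphi(v)$ for a linear form $\varphi$ of norm at least $c$. As $|v|\geq1$, the second bound also follows from (F4). The case of $X$ is symmetric.
\end{proof}

\section{Fourier transforms of affine recursions}\label{secaffine}

We show here that the Fourier transform of $\overline Y$ is polynomially small away from a sparse set. Statements of this kind are known for self-similar measures \cite{Ts}, for their images on curves \cite{AK} and for affinely non-concentrated measures \cite{Kh}, and they are related to uncertainty principles in \cite{BKS}. We need a version in which the steps are unbounded, dependent and not conformal. Its proof combines Dolgopyat's majorants \cite{Do}, in the spirit of \cite{DJ,BLT}, with a counting argument of Erd\H{o}s--Kahane type.

\subsection{A general estimate}
We work on a countable product of probability spaces, indexed by $j\geq1$. The symbols $\E_j$ and $\PP_j$ denote integration over the coordinates of index $>j$. Let $E$ be a Euclidean space of dimension $d$ and let $(Y_j)_{j\geq0}$ be random vectors in $E$ such that
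$$Y_{j-1}=b_j+T_jY_j,$$
where $b_j\in E$ and $T_j\in{\rm GL}(E)$ depend only on the first $j$ coordinates. Assume that, for some $0<\gamma\leq\frac12$ and $C_0\geq1$, almost surely,
\begin{gather}
\E_j\|T_{j+1}\|^{2\gamma}\leq\tfrac1{16},\qquad\E_j\|T_{j+1}^{-1}\|^{2\gamma}\leq C_0,\qquad\E_j|Y_j|^{2\gamma}\leq C_0,\label{H1}\\
\PP_j(|\langle{\bf e},Y_j\rangle-s|\leq r)\leq C_0r^\gamma\qquad(|{\bf e}|=1,\ s\in\mathbb R,\ r>0).\label{H2}
\end{gather}

\begin{Prop}\label{sparse}
For every $\theta>0$ there exist $c,C>0$, depending only on $d,\gamma,C_0,\theta$, with the following property. Let $R\geq2$ and let $\varrho$ be a measure of mass at most $1$ on $\{\zeta\in E:|\zeta|\leq R\}$ which gives mass at most $R^{-\theta}$ to every closed ball of radius $1$. Then
$$\int\big|\E e^{i\langle\zeta,Y_0\rangle}\big|^2\de\varrho(\zeta)\leq CR^{-c}.$$
\end{Prop}

Until the end of the proof, all constants depend only on $d,\gamma,C_0,\theta$. Put $\Lambda_j=T_1\cdots T_j$, $|\zeta|_j=|\Lambda_j^*\zeta|$ and
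$$\Phi_j(\zeta)=\E_je^{i\langle\zeta,\Lambda_jY_j\rangle}=\E_j\big[e^{i\langle\zeta,\Lambda_jb_{j+1}\rangle}\Phi_{j+1}(\zeta)\big].$$
Let $n=\lceil\log R\rceil$, and let $0<\varepsilon\leq\frac12$ be a parameter. Define $m_j=1$ for $j\geq n$ and, for $j<n$,
$$m_j(\zeta)=\max\Big(|\Phi_j(\zeta)|,\ (1-\varepsilon)\big(\E_jm_{j+1}(\zeta)^2\big)^{1/2}\Big).$$
These functions are positive and dominate $|\Phi_j|$. For $j<n$, we say that $\zeta$ is \emph{$j$-resonant} if $m_j(\zeta)=|\Phi_j(\zeta)|$. This property depends only on the first $j$ coordinates.

\begin{Lem}\label{regular}
Put $C_1=8\sqrt{2C_0}$. For all $j,\zeta,\zeta'$,
$$|\Phi_j(\zeta')-\Phi_j(\zeta)|\leq C_1|\zeta'-\zeta|_j^\gamma\,m_j(\zeta).$$
\end{Lem}

\begin{proof}
For $j\geq n$, this follows from \eqref{H1} and the inequality $|e^{is}-1|\leq2|s|^\gamma$. For $j<n$, we use descending induction. Since $b_{j+1}=Y_j-T_{j+1}Y_{j+1}$, we have $\E_j|b_{j+1}|^{2\gamma}\leq2C_0$. The left-hand side is at most
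\begin{multline*}
|\zeta'-\zeta|_j^\gamma\,\E_j\big[(C_1\|T_{j+1}\|^\gamma+2|b_{j+1}|^\gamma)m_{j+1}(\zeta)\big]\\
\leq\tfrac12C_1|\zeta'-\zeta|_j^\gamma\big(\E_jm_{j+1}(\zeta)^2\big)^{1/2},
\end{multline*}
by the Cauchy--Schwarz inequality. We conclude because $1-\varepsilon\geq\frac12$.
\end{proof}

The next lemma says that two resonant frequencies are either very close or far apart.

\begin{Lem}\label{annulus}
There is $0<r_0\leq1$ such that, for every $0<r<r_0$, one can choose $\varepsilon$, independently of $R$, so that no two $j$-resonant vectors satisfy $r\leq|\zeta'-\zeta|_j\leq r_0$.
\end{Lem}

\begin{proof}
Let $Y_j'$ be an independent copy of $Y_j$ under $\PP_j$. By \eqref{H1} and \eqref{H2}, there is $r_0\leq1$ such that, for every unit vector ${\bf e}$, we have $r_0\leq|\langle{\bf e},Y_j-Y_j'\rangle|\leq r_0^{-1}$ with probability at least $\frac12$. If $r\leq|\vartheta|_j\leq r_0$, it follows that
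$$|\Phi_j(\vartheta)|^2=\E_j\cos\langle\Lambda_j^*\vartheta,Y_j-Y_j'\rangle\leq\tfrac12(1+\cos(rr_0)).$$
Thus $|\Phi_j(\vartheta)|\leq1-c_r$ for some $c_r>0$.

Let $\zeta$ be $j$-resonant, put $m=m_j(\zeta)$, and let $\zeta'=\zeta+\vartheta$ with $\vartheta$ as above. The vector $\Sigma_l=Y_0-\Lambda_lY_l$ depends only on the first $l$ coordinates, and
$$\widetilde\Phi_l(\zeta)=e^{i\langle\zeta,\Sigma_l\rangle}\Phi_l(\zeta)=\E_le^{i\langle\zeta,Y_0\rangle}$$
is a martingale. Take $l=j+q$. The definition of the majorants gives $\E_jm_l(\zeta)^2\leq(1-\varepsilon)^{-2q}m^2$. Since $|\widetilde\Phi_j(\zeta)|=m$, we get
$$\E_j|\widetilde\Phi_l(\zeta)-\widetilde\Phi_j(\zeta)|^2\leq\big((1-\varepsilon)^{-2q}-1\big)m^2.$$
Next, $\E_j|\vartheta|_l^{2\gamma}\leq16^{-q}$. Hence, by Lemma \ref{regular} and \eqref{H1},
\begin{gather*}
\E_j\big|\widetilde\Phi_l(\zeta')-e^{i\langle\vartheta,\Sigma_l\rangle}\widetilde\Phi_l(\zeta)\big|\leq C_14^{-q}(1-\varepsilon)^{-q}m,\\
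\big|\E_je^{i\langle\vartheta,\Sigma_l\rangle}\big|\leq|\Phi_j(\vartheta)|+2\E_j\big[|\vartheta|_l^\gamma|Y_l|^\gamma\big]\leq1-c_r+C_14^{-q}.
\end{gather*}
As $\widetilde\Phi_j(\zeta')=\E_j\widetilde\Phi_l(\zeta')$, these three bounds yield
$$\frac{|\Phi_j(\zeta')|}{m}\leq1-c_r+2C_14^{-q}(1-\varepsilon)^{-q}+\big((1-\varepsilon)^{-2q}-1\big)^{1/2}.$$
Choose $q$ large and then $\varepsilon$ small, so that the right-hand side is $<1$. Then $|\Phi_j(\zeta')|<|\Phi_j(\zeta)|$. If $\zeta'$ were also $j$-resonant, the opposite inequality would hold as well, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sparse}]
Put $\beta_j=\max(1,\|T_j^{-1}\|)$, and let $\Delta$ be the product of the numbers $5\beta_j$ over those $j\leq n$ for which $\beta_j>r_0/r$. By \eqref{H1},
$$\E\Delta^\gamma\leq\big(1+5C_0(r/r_0)^\gamma\big)^n,\qquad\E\|\Lambda_n\|^{2\gamma}\leq16^{-n}.$$
Fix $r$ so small that the first bound is at most $e^{\gamma\theta n/(8d)}$, and take $\varepsilon$ from Lemma \ref{annulus}. By Markov's inequality, outside an event of probability $Ce^{-cn}$,
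\begin{equation}\label{goodpath}
\Delta^d\leq e^{\theta n/4}\quad\text{and}\quad2R\|\Lambda_n\|\leq r_0.
\end{equation}

Let $J(\zeta)$ be the set of $0\leq j<n$ for which $\zeta$ is not $j$-resonant. We always have $m_j(\zeta)^2\leq\E_jm_{j+1}(\zeta)^2$, with an extra factor $(1-\varepsilon)^2$ on the right if $j\in J(\zeta)$. Therefore
\begin{equation}\label{product}
|\Phi_0(\zeta)|^2\leq\E(1-\varepsilon)^{2|J(\zeta)|}.
\end{equation}

Fix a sample point satisfying \eqref{goodpath} and a set $J$. Let $N_j$ be the least number of pieces, of diameter at most $r_0$ for the norm $|\cdot|_j$, into which $\{\zeta:|\zeta|\leq R,\ J(\zeta)=J\}$ can be divided. By \eqref{goodpath}, $N_n\leq1$. Since $|\cdot|_{j-1}\leq\beta_j|\cdot|_j$, we always have $N_{j-1}\leq(5\beta_j)^dN_j$. If $j\notin J\cup\{n\}$, Lemma \ref{annulus} shows that the pieces at level $j$ have diameter at most $r$. If moreover $\beta_j\leq r_0/r$, we thus have $N_{j-1}\leq N_j$. Altogether,
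$$N_0\leq(5r_0/r)^{d(|J|+1)}\Delta^d.$$
Choose $\theta'>0$ so small that the sum of $(5r_0/r)^{d(|J|+1)}$ over all $J$ with $|J|\leq\theta'n$ is at most $Ce^{\theta n/4}$. Under \eqref{goodpath}, the set of $\zeta$ with $|J(\zeta)|\leq\theta'n$ then has $\varrho$-measure at most $Ce^{\theta n/2}R^{-\theta}$. Integrating \eqref{product} and using Fubini's theorem, we obtain
$$\int|\Phi_0|^2\de\varrho\leq(1-\varepsilon)^{2\theta'n}+Ce^{-cn}+Ce^{\theta n/2}R^{-\theta}.$$
As $n=\lceil\log R\rceil$, the proposition follows.
\end{proof}

\subsection{Bilinear phases}
We apply this estimate to the coordinates of Lemma \ref{coordinates}.

\begin{Cor}\label{bilinear}
Let $k,\ell\in K$ and let $X,Y$ be as in Lemma \ref{coordinates}. Let $f,\phi$ be square integrable complex random variables such that $(Y,f)$ is independent of $(X,\phi)$. For every real bilinear form $b\neq0$ on $E^+\times E^-$,
$$\big|\E\big[e^{ib(\overline X,\overline Y)}f\overline\phi\,\big]\big|\leq C\|b\|^{-c}\|f\|_2\|\phi\|_2,$$
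where $c$ and $C$ do not depend on $k,\ell$.
\end{Cor}

\begin{proof}
We first build a recursion for $\overline Y$. Group the letters in (F1) into blocks of length $q$, with products $w_1,w_2,\ldots$. We get flags $\xi_{(j)}$ with law $\nu$, depending only on the blocks of index $>j$, such that $\xi_{(j-1)}=w_j\xi_{(j)}$. Starting from $\ell_0=\ell$, use the Iwasawa decomposition to write
$$\ell_{j-1}w_j=e^{y_j}e^{H_j}\ell_j\qquad(y_j\in\mathfrak u^-,\ H_j\in\mathfrak a,\ \ell_j\in K).$$
Let $Y_j\in E^-$ be the vector $\overline Y$ attached to $\ell_j\xi_{(j)}$. The map $e^Y\mapsto\overline Y$ is a homomorphism $U^-\to E^-$, so
$$Y_{j-1}=\overline{y_j}+T_jY_j,\qquad T_j=\Ad(e^{H_j})_{|E^-}.$$
The eigenvalues of $T_j$ are eigenvalues of $\Ad(e^{y_j}e^{H_j})$, whence $\|T_j^{\pm1}\|\leq\|w_j\|$. Besides, $-H_j$ is the value at $(w_j^{-1},\ell_{j-1}^{-1}\eta_0)$ of the Iwasawa cocycle relative to $P^-$. By (F2) for $\check\mu$, we have $\PP_{j-1}(\|T_j\|>e^{-cq})\leq Ce^{-cq}$. Hence
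$$\E_{j-1}\|T_j\|^{2\gamma}\leq e^{-2\gamma cq}+Ce^{-cq/2}\Big(\int\|g\|^{4\gamma}\de\mu\Big)^{q/2}.$$
This is at most $\frac1{16}$ if $\gamma$ is chosen small and then $q$ large. The other conditions in \eqref{H1} and \eqref{H2} follow from the moment assumption and Lemma \ref{coordinates}, uniformly in $\ell$.

Let $\mathcal T$ be the operator with kernel $e^{ib}$ between the $L^2$ spaces of the laws of $\overline Y$ and $\overline X$. Replacing $f$ and $\phi$ by their conditional expectations given $\overline Y$ and $\overline X$, we are reduced to bounding $\|\mathcal T\|$. We may assume that $s=\|b\|$ is large. Let $X'$ be an independent copy of $X$ and let $\varrho$ be the law of the vector $\zeta$ defined by $\langle\zeta,\cdot\rangle=b(\overline X-\overline{X'},\cdot)$. Then
$$\|\mathcal T\|^4\leq\|\mathcal T\mathcal T^*\|_{\rm HS}^2=\int\big|\E e^{i\langle\zeta,\overline Y\rangle}\big|^2\de\varrho(\zeta).$$
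By Lemma \ref{coordinates}, $\varrho(|\zeta|>s^2)\leq Cs^{-a}$. Pairing $\zeta$ with a unit vector ${\bf e}$ such that $\|b(\cdot,{\bf e})\|=s$, the same lemma shows that balls of radius $1$ have $\varrho$-measure at most $Cs^{-a}$. We conclude by applying Proposition \ref{sparse}, with $R=s^2$ and $\theta=a/3$, to the restriction of $\varrho$ to $\{|\zeta|\leq R\}$.
\end{proof}

\section{Asymptotic expansion of the Bruhat projection}\label{secexpansion}

Our next task is to approximate $\pi\circ\delta$ by scalar bilinear phases. The leading term is a Lie bracket, as in \cite[Sect. 7]{GQX1} and \cite{OS}. Since the simple roots contract at different speeds, the remainder has to be controlled root by root.

\subsection{The leading term}
For $\alpha\in\Pi$, let $\mathfrak z_\alpha=[\mathfrak g_\alpha,\mathfrak g_{-\alpha}]$. This is an $\Ad Z$-invariant ideal of $\mathfrak z$. For $\Theta\subset\Pi$, put $\mathfrak z_\Theta=\sum_{\alpha\in\Theta}\mathfrak z_\alpha$, and let $\mathfrak u_\Theta$ and $\mathfrak u_\Theta^-$ be the sums of the positive and negative root spaces for the roots in the span of $\Theta$.

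\begin{Lem}\label{subalgebra}
The space $\mathfrak s_\Theta=\mathfrak u^-_\Theta\oplus\mathfrak z_\Theta\oplus\mathfrak u_\Theta$ is a subalgebra. We have $\mathfrak s_\Pi=\mathfrak s_0$ and $\mathfrak z_\Pi=\mathfrak z_0$.
\end{Lem}

\begin{proof}
We must check that $[\mathfrak g_\beta,\mathfrak g_{-\beta}]\subset\mathfrak z_\Theta$ when $\mathfrak g_\beta\subset\mathfrak u_\Theta$. For a nondegenerate invariant form on $\mathfrak g$, the orthogonal of $[\mathfrak g_\beta,\mathfrak g_{-\beta}]$ in $\mathfrak z$ is the centralizer of $\mathfrak g_\beta$ in $\mathfrak z$. As $\mathfrak u_\Theta$ is generated by the $\mathfrak g_\alpha$ with $\alpha\in\Theta$, this centralizer contains the orthogonal of $\mathfrak z_\Theta$. This proves the inclusion. Finally, $\mathfrak s_\Pi$ is normalized by $\mathfrak z$, so it is the ideal generated by $\mathfrak u$ and $\mathfrak u^-$, which is $\mathfrak s_0$.
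\end{proof}

Put $|\pi|_\alpha=\|\de\pi_{|\mathfrak z_\alpha}\|$, so that $|\pi|\asymp\max_\alpha|\pi|_\alpha$. A tuple ${\bf t}=(t_\alpha)\in\mathbb C^\Pi$ acts on $\mathfrak u_{\mathbb C}$ and on $\mathfrak u^-_{\mathbb C}$ by multiplying the root spaces of $\pm\sum k_\alpha\alpha$ by ${\bf t}^{\bf k}=\prod t_\alpha^{k_\alpha}$. For ${\bf t}\in(0,1]^\Pi$, set
\begin{equation}\label{st}
t=\max_\alpha t_\alpha,\quad s=\max_\alpha t_\alpha|\pi|_\alpha,\quad\Psi(\overline X,\overline Y)=\sum_{\alpha\in\Pi}t_\alpha[X_\alpha,Y_{-\alpha}].
\end{equation}

\begin{Lem}\label{expansion}
There are $c,C>0$ such that, if $L\geq1$, $tL^2\leq c$, and $X\in\mathfrak u$, $Y\in\mathfrak u^-$ have norm at most $L$, then
$$\big\|\pi(\delta(e^Xe^{{\bf t}Y}))-\pi(e^{\Psi(\overline X,\overline Y)})\big\|\leq CL^4st.$$
\end{Lem}

\begin{proof}
Fix a small $r_1\leq1$ such that $\log\delta(e^{X'}e^{Y'})$ is holomorphic and bounded for complex $X',Y'$ of norm less than $2r_1$. Put $r=r_1/L$ and ${\bf r}=(r,\ldots,r)$. As $\delta$ is invariant under conjugation by $\exp\mathfrak a$,
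$$\delta(e^Xe^{{\bf t}Y})=\delta(e^{{\bf r}X}e^{({\bf t}/r)Y}).$$
Its logarithm is therefore a bounded holomorphic function of ${\bf t}$ on the polydisc of radius $r^2$, vanishing at $0$. Write it as $\sum_{{\bf k}\neq0}\Xi_{\bf k}{\bf t}^{\bf k}$, with $\Xi_{\bf k}\in\mathfrak z$ and $|\Xi_{\bf k}|\leq Cr^{-2|{\bf k}|}$.

We have $\delta(e^Xe^{{\bf t}Y})=\delta(\exp(\Ad(e^X){\bf t}Y))$. Hence the coefficient of $t_\alpha$ is the component in $\mathfrak z$ of $\Ad(e^X)Y_{-\alpha}$. Since $\alpha$ is simple, this is $[X_\alpha,Y_{-\alpha}]$. So the linear part of the series is $\Psi(\overline X,\overline Y)$.

Suppose that ${\bf t}$ is real and vanishes outside $\Theta$, so that ${\bf t}Y\in\mathfrak u_\Theta^-$. Write $e^X=e^{X_\Theta}u$, with $X_\Theta\in\mathfrak u_\Theta$ and $u$ in the unipotent radical of the standard parabolic subgroup attached to $\Theta$. This radical is normalized by $e^{{\bf t}Y}$. Thus $\delta(e^Xe^{{\bf t}Y})=\delta(e^{X_\Theta}e^{{\bf t}Y})$, whose logarithm lies in $\mathfrak z_\Theta$ for small ${\bf t}$, by Lemma \ref{subalgebra}. Consequently $\Xi_{\bf k}\in\mathfrak z_\Theta$ when $\Theta$ is the support of ${\bf k}$.

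Returning to the given ${\bf t}$, we deduce that
$$\|\de\pi(\Xi_{\bf k})\|\,{\bf t}^{\bf k}\leq Cr^{-2|{\bf k}|}\,{\bf t}^{\bf k}\max_{k_\alpha\neq0}|\pi|_\alpha\leq Cr^{-2|{\bf k}|}st^{|{\bf k}|-1}.$$
If $t\leq r^2/2$, the sum over $|{\bf k}|\geq2$ is at most $CL^4st$. The exponential is $1$-Lipschitz on skew-Hermitian operators, and the lemma follows.
\end{proof}

\subsection{Reduction to scalar phases}
To deal with representations of dimension $>1$, we use coherent states, as in the study of classical limits for compact groups \cite{Si}. We give $M$ its Haar probability measure.

\begin{Lem}\label{coherent}
For every irreducible $\pi$, there exist a linear isometry $W:V_\pi\to L^2(M)$ and a continuous family $(p_m)_{m\in M}$ in $\mathfrak z^*$ such that $\|{p_m}_{|\mathfrak z_\alpha}\|\geq|\pi|_\alpha-C$ for all $m,\alpha$ and, for $H=\sum H_\alpha$ with $H_\alpha\in\mathfrak z_\alpha$,
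$$\|W\pi(e^H)-e^{ip_\bullet(H)}W\|\leq C\sum_\alpha|\pi|_\alpha^{1/2}|H_\alpha|.$$
Here $e^{ip_\bullet(H)}$ is the multiplication by $m\mapsto e^{ip_m(H)}$.
\end{Lem}

\begin{proof}
The scalar product of $\mathfrak z$ is $\Ad Z$-invariant, so $\mathfrak z$ is a compact Lie algebra. Let $v_0\in V_\pi$ be a unit highest weight vector for $\mathfrak z_{\mathbb C}$. It is also a highest weight vector for each ideal of $\mathfrak z$. Put
$$p(H)=-i\langle\de\pi(H)v_0,v_0\rangle,\qquad p_m=p\circ\Ad m,$$
and $Wv(m)=(\dim V_\pi)^{1/2}\langle\pi(m)v,v_0\rangle$. As $\pi_{|M}$ is irreducible, $W$ is an isometry by Schur's orthogonality relations.

Fix $\alpha$, let $(H_j)$ be an orthonormal basis of $\mathfrak z_\alpha$ and put $q=\|p_{|\mathfrak z_\alpha}\|\leq|\pi|_\alpha$. The Casimir operator $-\sum\de\pi(H_j)^2$ commutes with $\pi(Z)$, so it is a scalar $\Omega$. Since it does not depend on the basis, $\Omega\geq|\pi|_\alpha^2$. The usual formula for its value on a highest weight vector gives $\Omega\leq q^2+Cq$. Hence $q\geq|\pi|_\alpha-C$. Moreover, the vectors $v_j=\de\pi(H_j)v_0-ip(H_j)v_0$ satisfy
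$$\sum_j|v_j|^2=\Omega-q^2\leq C|\pi|_\alpha.$$
For $H\in\mathfrak z_\alpha$ and $v\in V_\pi$, we have
\begin{multline*}
W(\de\pi(H)v)(m)-ip_m(H)Wv(m)\\
=-(\dim V_\pi)^{1/2}\sum_j\langle\Ad(m)H,H_j\rangle\langle\pi(m)v,v_j\rangle .
\end{multline*}
By the orthogonality relations again, this function has $L^2$ norm at most $C|\pi|_\alpha^{1/2}|H||v|$. We sum over $\alpha$ and use Duhamel's inequality $\|We^{A}-e^{A'}W\|\leq\|WA-A'W\|$, valid for bounded skew-adjoint operators $A,A'$.
\end{proof}

\section{The Bruhat kernel}

We can now prove the central estimate. For a finite-dimensional unitary representation $\pi$ of $Z$, let $\tau(\pi)\leq1$ be the best constant in the inequality
\begin{equation}\label{tau}
\big|\E\langle\pi(\delta(yx))f,\phi\rangle\big|\leq\tau(\pi)\|f\|_2\|\phi\|_2 .
\end{equation}
Here $(x,f)$ and $(y,\phi)$ range over independent random variables in $G\times V_\pi$ such that $x\xi_0$ has law $\nu$ and $y^{-1}\eta_0$ has law $\check\nu$. The element $\delta(yx)$ exists almost surely, by Lemma \ref{coordinates}.

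Replacing $x$ by $xzu$ and $y$ by $u^-z'y$ only multiplies $f$ and $\phi$ by unitary operators. We may therefore take $x$ and $y$ to be Borel functions of the two flags, and then condition $f$ and $\phi$ on these flags. This shows that $\tau(\pi)$ is the norm of an integral operator $L^2(\nu;V_\pi)\to L^2(\check\nu;V_\pi)$. It can be computed with any one choice of $(x,y)$, letting $f$ be a function of $x$ and $\phi$ a function of $y$. On a direct sum, $\tau$ is the maximum of its values on the summands.

\begin{Prop}\label{kernel}
For every $r>0$ there is $c_r>0$ such that $\tau(\pi)\leq\jp^{-c_r}$ for all irreducible $\pi$ with $|\pi|\geq r$.
\end{Prop}

It suffices to prove that $\tau(\pi)\leq C|\pi|^{-c}$ for large $|\pi|$, and that $\tau(\pi)$ stays away from $1$ when $|\pi|\geq r$. We treat these two points in turn.

\subsection{Large frequencies}\label{large}
Let $x,y$ be as above, and let $w=ke^{\kappa(w)}\ell$ have law $\mu^{*n}$ and be independent of them. Write $\ell x=e^Yzu$ and $yk=u^-z'e^X$, and put $t_\alpha=e^{-\alpha(\kappa(w))}$. Then
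\begin{equation}\label{insert}
wx=ke^{{\bf t}Y}e^{\kappa(w)}zu,\qquad\delta(ywx)=z'\,\delta(e^Xe^{{\bf t}Y})\,e^{\kappa(w)}z.
\end{equation}
Given $w$, the vectors $X$ and $Y$ are independent and are those of Lemma \ref{coordinates}. Put $\varepsilon=\frac14\min_\alpha\alpha(\sigma_\mu)$ and $L=e^{\varepsilon n/4}$. Call $w$ \emph{typical} if $|\alpha(\kappa(w)-n\sigma_\mu)|\leq\varepsilon n/2$ for all $\alpha\in\Pi$. In that case $t\leq e^{-7\varepsilon n/2}$. By (F2) and Lemma \ref{coordinates},
\begin{equation}\label{typical}
\PP(w\text{ is not typical})\leq Ce^{-cn},\quad\PP\big(\max(|X|,|Y|)>L\,\big|\,w\big)\leq Ce^{-cn}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{kernel} for large $|\pi|$]
Let $n$ be the largest integer for which $\max_\alpha|\pi|_\alpha e^{-n(\alpha(\sigma_\mu)+\varepsilon)}\geq1$. Then $n\asymp\log|\pi|$. For typical $w$, the numbers in \eqref{st} satisfy
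$$e^{\varepsilon n/2}\leq s\leq Ce^{3\varepsilon n/2},\qquad st\leq Ce^{-2\varepsilon n}.$$
By stationarity, we may compute $\tau(\pi)$ with the pair $(wx,y)$. By \eqref{typical} and the Cauchy--Schwarz inequality, the atypical $w$ contribute at most $Ce^{-cn}\|f\|_2\|\phi\|_2$. It is thus enough to prove a bound of the same form conditionally on a typical $w$. We fix such a $w$; expectations and norms are now conditional.

By \eqref{insert}, after multiplying $f$ by $\pi(e^{\kappa(w)}z)$ and $\phi$ by $\pi(z')^{-1}$, the quantity to be bounded is $\E\langle\pi(\delta(e^Xe^{{\bf t}Y}))f,\phi\rangle$. Put $b_m=p_m\circ\Psi$. When $|X|,|Y|\leq L$, Lemmas \ref{expansion} and \ref{coherent} show that the scalar product differs from
$$I=\int_Me^{ib_m(\overline X,\overline Y)}\,Wf(m)\,\overline{W\phi(m)}\,\de m$$
by at most
$$C\big(L^4st+L^2(st)^{1/2}\big)|f||\phi|\leq Ce^{-\varepsilon n/2}|f||\phi|.$$
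In all cases the difference is at most $2|f||\phi|$. Since $f$ and $\phi$ are independent, \eqref{typical} shows that its expectation is at most $Ce^{-cn}\|f\|_2\|\phi\|_2$.

The brackets $[X_\alpha,Y_{-\alpha}]$ span $\mathfrak z_\alpha$, so for every $m$,
$$\|b_m\|\geq c\max_\alpha t_\alpha\|{p_m}_{|\mathfrak z_\alpha}\|\geq c(s-C).$$
Corollary \ref{bilinear} now gives
$$|\E I|\leq Ce^{-cn}\int_M\|Wf(m)\|_2\|W\phi(m)\|_2\,\de m\leq Ce^{-cn}\|f\|_2\|\phi\|_2,$$
because $W$ is an isometry. Hence $\tau(\pi)\leq Ce^{-cn}$, which is the required power of $|\pi|$.
\end{proof}

\subsection{Bounded frequencies}
Tensor powers reduce this case to the previous one.

\begin{proof}[End of the proof of Proposition \ref{kernel}]
Fix $R$ such that $\tau(\pi')\leq\frac12$ whenever $\pi'$ is irreducible and $|\pi'|>R$. Let $|\pi|\geq r$. Denote by $\mathsf p$ the orthogonal projection of $V_\pi^{\otimes k}$ onto the sum of the irreducible components $\pi'$ with $|\pi'|>R$. We claim that, for some $k$ depending only on $r$,
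\begin{equation}\label{tensor}
|\mathsf pv^{\otimes k}|^2\geq c\quad\text{for all unit vectors }v\in V_\pi .
\end{equation}

The Casimir operator of $\mathfrak z_0$ is a scalar $\geq|\pi|^2$. So there is a unit vector $H\in\mathfrak z_0$ with $|\de\pi(H)v|^2\geq|\pi|^2/\dim\mathfrak z_0$. The spectral measure of $-i\,\de\pi^{\otimes k}(H)$ at $v^{\otimes k}$ is the law of a sum $\Sigma$ of $k$ independent copies of a variable which is bounded by $|\pi|$ and has second moment at least $c|\pi|^2$. Thus $\E\Sigma^2\geq ck|\pi|^2$ and
$$\E\Sigma^4\leq8(\E\Sigma)^4+Ck^2|\pi|^4\leq C(\E\Sigma^2)^2.$$
By the Paley--Zygmund inequality, $\PP(|\Sigma|>R)\geq c$ as soon as $k\geq CR^2/r^2$. On the kernel of $\mathsf p$, the operator $\de\pi^{\otimes k}(H)$ has norm at most $R$. This proves \eqref{tensor}.

Now take $f,\phi$ as in \eqref{tau} with $\|f\|_2=\|\phi\|_2=1$, and put $\Delta=\E|\pi(\delta(yx))f-\phi|^2$. The infimum of $\Delta$ is $2-2\tau(\pi)$. By independence,
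$$\Delta\geq2-2\,\E|f|\,\E|\phi|\geq\E(|f|-1)^2,$$
and likewise for $\phi$. We may therefore normalize $f$ and $\phi$ to unit vectors, at the cost of replacing $\Delta$ by at most $9\Delta$. For unit vectors, $|v^{\otimes k}-v'^{\otimes k}|\leq k|v-v'|$. Hence
\begin{align*}
9k^2\Delta&\geq\E\big|\pi^{\otimes k}(\delta(yx))\mathsf pf^{\otimes k}-\mathsf p\phi^{\otimes k}\big|^2\\
&\geq\tfrac12\big(\|\mathsf pf^{\otimes k}\|_2^2+\|\mathsf p\phi^{\otimes k}\|_2^2\big)\geq c,
\end{align*}
by the choice of $R$ and \eqref{tensor}. Thus $\tau(\pi)\leq1-c/k^2$.
\end{proof}

\section{Cross ratios and defects}

In this section we apply Proposition \ref{kernel} to characters and deduce Theorems \ref{decay} and \ref{generation}.

\subsection{Random cross ratios}
Let $x,x',y,y'$ be independent random elements of $K$ such that $x\xi_0,x'\xi_0$ have law $\nu$ and $y^{-1}\eta_0,y'^{-1}\eta_0$ have law $\check\nu$. We define $\omega$ as the law of
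\begin{equation}\label{crossratio}
z=\delta(yx')\delta(y'x)\delta(yx)^{-1}\delta(y'x')^{-1}\in Z/[Z,Z].
\end{equation}
This element depends only on the four flags; it is their cross ratio in the sense of \cite[Sect. 2]{GQX1}. It belongs to $B$, since $\delta(g)$ and $g$ agree modulo $S$.

\begin{proof}[Proof of Theorem \ref{decay}(ii)]
Extend $\chi$ to a unitary character of $Z/[Z,Z]$. Integrating over $y$ and $y'$ first gives
$$\widehat\omega(\chi)=\E_{x,x'}\big|\E_y\,\chi(\delta(yx'))\overline{\chi(\delta(yx))}\big|^2\geq0.$$
If instead we fix $x$ and $y$, the expectation over $(x',y')$ is of the form \eqref{tau} for the character $\overline\chi$. So $\widehat\omega(\chi)\leq\tau(\overline\chi)$. The compact simple ideals of $\mathfrak g$ lie in $[\mathfrak z,\mathfrak z]$, hence $\mathfrak z_0$ maps onto the Lie algebra of $B$. Therefore $\|\de\chi\|\leq C\|\de\chi_{|\mathfrak z_0}\|$, and Proposition \ref{kernel} gives the decay. As $B$ is the product of a vector space, a torus and a finite group, the last assertion follows by Fourier inversion.
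\end{proof}

\subsection{Defects of random pairs}
We now establish a probabilistic counterpart of \cite[Prop. 2.5]{GQX1}. An endomorphism is called proximal if it has a single eigenvalue of maximal modulus, counted with multiplicity. By \cite[Lemma 2.4, Cor. 4.2 and Lemma 5.2]{GQX1}, there is a finite set $\mathcal R$ of irreducible complex rational representations of ${\bf G}$ with the following properties.
\begin{itemize}
\item Each $\rho\in\mathcal R$ has a $P$-invariant line, on which $Z$ acts by a character $\chi_\rho$. These characters embed $Z/[Z,Z]$ as a closed subgroup of $(\mathbb C^\star)^{\mathcal R}$.
\item An element $g$ is loxodromic if and only if all the $\rho(g)$ are proximal. The dominant eigenvalue of $\rho(g)$ is then $\chi_\rho(\lambda(g))$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{decay}(i)]
Call a sequence of random variables $(u_n)$ \emph{negligible} if $\PP(|u_n|>e^{-cn})$ decays exponentially for some $c>0$. Call it \emph{tame} if $\PP(|u_n|>e^{\varepsilon n})$ decays exponentially for every $\varepsilon>0$. The product of a tame sequence and a negligible one is negligible.

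Write $g=w_1w_2$, where $w_1,w_2$ are independent products of $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ letters. Let $\xi_1,\eta_1$ be further independent flags with laws $\nu,\check\nu$. Choose $x,y\in K$ as Borel functions of the flags
$$x\xi_0=w_1\xi_1,\qquad y^{-1}\eta_0=w_2^{-1}\eta_1 .$$
These flags are independent, with laws $\nu$ and $\check\nu$. Let $(h,x',y')$ be an independent copy of $(g,x,y)$, and define $z$ by \eqref{crossratio}. It has law $\omega$.

Fix $\rho\in\mathcal R$, with a $K$-invariant Hermitian norm for which $\exp\mathfrak a$ is self-adjoint. Let $v_0$ be a unit vector of the invariant line and $\varphi_0=\langle\cdot,v_0\rangle$. On $U^-ZU$ we have $\varphi_0(\rho(\cdot)v_0)=\chi_\rho\circ\delta$. Put $v=\rho(x)v_0$ and $\varphi=\varphi_0\circ\rho(y)$, and define $v',\varphi'$ similarly. Then
$$\chi_\rho(z)=\frac{\varphi(v')\varphi'(v)}{\varphi(v)\varphi'(v')}.$$
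If $\ell\in K$ and $\ell x\xi_0=e^Y\xi_0$, then $|\varphi_0(\rho(\ell x)v_0)|^{-1}=|\rho(e^Y)v_0|$, which is polynomially bounded in $Y$. So, by Lemma \ref{coordinates}, such a coefficient has a tame inverse whenever $x\xi_0$ has law $\nu$ and $\ell$ is independent of $x$. The symmetric statement holds for $\check\nu$. In particular, the four factors of $\chi_\rho(z)$ have tame inverses.

For $w=ke^{\kappa(w)}\ell$, we have $\|\rho(w)\|=\chi_\rho(e^{\kappa(w)})$, and the operator $\widehat w=\rho(w)/\|\rho(w)\|$ is within $\max_\alpha e^{-\alpha(\kappa(w))}$ of $\rho(k)v_0\otimes\varphi_0\rho(\ell)$. By (F2), this error is negligible for $w_j=k_je^{\kappa(w_j)}\ell_j$, $j=1,2$. Apply $\widehat w_1$ to a unit vector representing $\xi_1$. By the previous paragraph, $v$ is a unimodular multiple of $\rho(k_1)v_0$, up to a negligible error. Likewise, $\varphi$ is a unimodular multiple of $\varphi_0\rho(\ell_2)$, up to a negligible error. Finally, $\|\widehat w_1\widehat w_2\|^{-1}$ is tame, by (F2) applied to $w_1$, $w_2$ and $g$. It follows that, for some random scalars $\varsigma,\varsigma'$ of modulus $1$, the differences
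$$\widehat g-\varsigma\,v\otimes\varphi,\qquad\widehat h-\varsigma'\,v'\otimes\varphi',\qquad\widehat g\,\widehat h-\varsigma\varsigma'\varphi(v')\,v\otimes\varphi'$$
are negligible.

The nonzero eigenvalues of these three operators of rank one are $\varsigma\varphi(v)$, $\varsigma'\varphi'(v')$ and $\varsigma\varsigma'\varphi(v')\varphi'(v)$, and they have tame inverses. On bounded sets of matrices, the spectrum counted with multiplicities is a H\"older continuous function. Hence, with probability exponentially close to $1$, the operators $\rho(g),\rho(h),\rho(gh)$ are proximal for all $\rho\in\mathcal R$, and each $\chi_\rho(D(g,h)z^{-1})$ is exponentially close to $1$. The result follows.
\end{proof}

\subsection{Bounded generation}

\begin{proof}[Proof of Theorem \ref{generation}]
Let $\mu$ be carried by a countable dense subset of $F$, with positive weights decreasing fast enough to ensure an exponential moment. Then Theorem \ref{decay} applies. For $N_0$ large, $\widehat\omega^{N_0}$ is integrable and nonnegative. So $\omega^{*N_0}$ has a continuous density, which is positive at $e$, hence on a connected open neighborhood $O$ of $e$. The density of $\omega^{*jN_0}$ is continuous and positive on $O^j$, and these open sets increase to $B^\circ$. Choose $j$ with $Q\subset O^j$ and put $N=2jN_0$.

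By Theorem \ref{decay}(i), the support of $\omega$ lies in $\overline{\mathcal D_\Gamma}$. The $\sigma$-compact set $(\overline{\mathcal D_\Gamma})^{N/2}$ thus has full measure for $\omega^{*N/2}$, and it contains Haar almost every point of $O^j$. For $z\in Q$ and almost every $u$ near $e$, it contains both $u$ and $zu^{-1}$. This proves (i).

Take $N$ independent copies $(g_l,h_l,z_l)$ of the coupling in Theorem \ref{decay}(i). Outside an event of probability $NCe^{-cn}$, all the pairs are admissible and $\prod D(g_l,h_l)$ is within $Ne^{-cn}$ of $\prod z_l$. Put $c'=c/(1+\dim B)$. The density of $\omega^{*N}$ is bounded below near $Q$. So, uniformly for $z\in Q$, the probability that $\prod z_l$ is within $e^{-c'n}$ of $z$ is at least a constant times $e^{-c'n\dim B}$. For large $n$ this exceeds $NCe^{-cn}$. This proves (ii), with any exponent smaller than $c'$.
\end{proof}

\begin{Ex}\label{sharp}
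Let $G={\rm SL}_2(\mathbb R)$, so that $B=\mathbb R^\star$. Let $a,b$ be matrices with positive entries and no common eigenline, and let $\Gamma_k$ be the Zariski dense semigroup generated by $a^k$ and $b^k$. The matrices $g/\|g\|_{\rm op}$, $g\in\Gamma_1$, stay in a compact set of matrices with positive entries, on which $D$ is a positive Lipschitz function of its two arguments. So $\overline{\mathcal D_{\Gamma_k}}$ is a compact subset of $B^\circ\neq B$, and $N$ must grow with $Q$. Two words in $a^k,b^k$ with the same first $n$ and last $n$ letters have normalized matrices at distance $O(e^{-ckn})$. Hence $\overline{\mathcal D_{\Gamma_k}}$ has upper box dimension $O(1/k)$, and its $N$-th power has empty interior unless $N\geq ck$.
\end{Ex}

\section{Spectral gap}

It remains to derive Theorem \ref{gap} from Proposition \ref{kernel}. The passage from an oscillatory integral bound to a spectral gap follows the general scheme of \cite{Do,Li}. We fix a small $\gamma$, on which constants may now depend, and write $\mathcal L=\mathcal L_{\pi,0}$. Note that $\|\mathcal Lf\|_\infty\leq\|f\|_\infty$.

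\subsection{Two inequalities}

\begin{Lem}\label{LY}
For $f\in\mathcal H_\pi$ and $n\geq0$, we have
$$\|\mathcal L^nf\|_\pi\leq Ce^{-cn}\|f\|_\pi+C\|f\|_\infty.$$
\end{Lem}

\begin{proof}
We claim that, for $g\in G$, $k\in K$ and $Y\in\mathfrak u^-$,
\begin{multline}\label{pointwise}
|f(gke^Y)-f(gk)|\\
\leq C[f]\,d(gke^Y\xi_0,gk\xi_0)^\gamma+C\|f\|_\infty\big(\jp\|g\||Y|\big)^\gamma .
\end{multline}
We may assume that $\|g\||Y|$ is small. Write $gk=k'p$ with $k'\in K$ and $p\in P$. The vector $\Ad(p)Y$ lies in $\mathfrak s_0$ and has norm at most $\|g\||Y|$. So its exponential is $e^{Y'}e^Hu$, where $u\in U$, and $Y'\in\mathfrak u^-$, $H\in\mathfrak z_0$ have norm at most $C\|g\||Y|$. Then $gke^Y=k'e^{Y'}e^Hup$, and the left-hand side of \eqref{pointwise} equals $|\pi(e^{-H})f(k'e^{Y'})-f(k')|$. The claim follows from the bounds $|Y'|\leq Cd(k'e^{Y'}\xi_0,k'\xi_0)$ and $\|\pi(e^{-H})-1\|\leq2(|\pi||H|)^\gamma$.

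Integrating \eqref{pointwise} and using (F3), we get
$$[\mathcal L^nf]\leq Ce^{-cn}[f]+C^{n+1}\jp^\gamma\|f\|_\infty.$$
We conclude by iterating this inequality for one value of $n$ such that $Ce^{-cn}\leq\frac12$.
\end{proof}

\begin{Lem}\label{sup}
For $f\in\mathcal H_\pi$ and $n\geq0$, we have
$$\|\mathcal L^{2n}f\|_\infty\leq\tau(\pi)\|f\|_\infty+Ce^{-cn}\jp\|f\|_\pi.$$
\end{Lem}

\begin{proof}
We may assume that $n$ is large. With the notation at the beginning of Subsection \ref{large}, formula \eqref{insert} gives
$$\pi(\delta(ywx))f(wx)=\pi(z')\,\pi(\delta(e^Xe^{{\bf t}Y}))f(ke^{{\bf t}Y}).$$
Suppose that $w$ is typical and $|X|,|Y|\leq L$. Then $\pi(\delta(e^Xe^{{\bf t}Y}))$ is within $CL^4t|\pi|$ of the identity, by Lemma \ref{expansion}, and $|f(ke^{{\bf t}Y})-f(k)|\leq(tL)^\gamma[f]$. Setting $\phi=\pi(z')f(k)$ and using \eqref{typical}, we obtain
$$\E\big|\pi(\delta(ywx))f(wx)-\phi\big|\leq Ce^{-cn}\jp\|f\|_\pi.$$
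Let $v(x)$ be a measurable unit vector with $\langle v(x),\mathcal L^nf(x)\rangle=|\mathcal L^nf(x)|$. The pairs $(x,v(x))$ and $(yw,\phi)$ are independent, and $(yw)^{-1}\eta_0$ has law $\check\nu$. By \eqref{tau},
$$\int|\mathcal L^nf|\,\de\nu=\E\langle v(x),f(wx)\rangle\leq\tau(\pi)\|f\|_\infty+Ce^{-cn}\jp\|f\|_\pi.$$
Here $|\mathcal L^nf|$ is viewed as a function on $G/P$. Its $\gamma$-H\"older constant is at most $C\jp\|f\|_\pi$, by Lemma \ref{LY}. By (F3) and the stationarity of $\nu$, for every $g\in G$,
$$|\mathcal L^{2n}f(g)|\leq\E|\mathcal L^nf(wg)|\leq\int|\mathcal L^nf|\,\de\nu+Ce^{-cn}\jp\|f\|_\pi.$$
The lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{gap}]
Constants may now depend on $r$. We begin with $\varpi=0$. By Lemma \ref{LY}, the powers of $\mathcal L$ are uniformly bounded. Applying Lemma \ref{sup} $j$ times and then Lemma \ref{LY}, we get
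$$\|\mathcal L^{(2j+1)n}\|\leq C\tau(\pi)^j+Cje^{-cn}\jp.$$
Recall that $\jp\geq2$. By Proposition \ref{kernel}, we can choose $j$ independent of $\pi$, and then $n\asymp\log\jp$, so that the right-hand side is at most $\jp^{-1}$. Put $n_1=(2j+1)n$. For every $l\geq0$,
\begin{equation}\label{unitary}
\|\mathcal L^l\|\leq C\jp^{-\lfloor l/n_1\rfloor}\leq C\jp e^{-cl}.
\end{equation}

We pass to $\varpi\neq0$ by interpolation. We have $|\sigma(g,\cdot)|\leq C(1+\log\|g\|)$, and both $g$ and $\sigma(g,\cdot)$ are $C\|g\|^C$-Lipschitz on $G/P$. Together with \eqref{pointwise}, this shows that $\mathcal L_{\pi,\varpi}$ is holomorphic in $\varpi\in\mathfrak a^*_{\mathbb C}$ and has norm at most $C$ for $|\varpi|<2r_1$, where $0<r_1\leq r/2$ does not depend on $\pi$.

Let $\vartheta\in\mathfrak a^*$ with $|\vartheta|\leq r_1$, and put $\pi'=\pi\otimes e^{-i\vartheta}$, so that $|\pi'|\geq r/2$. Multiplication by $x\mapsto e^{i\vartheta(\sigma(x,\xi_0))}$ is an isomorphism $\mathcal H_\pi\to\mathcal H_{\pi'}$, uniformly bounded together with its inverse. By the cocycle identity, it conjugates $\mathcal L_{\pi,i\vartheta}$ to $\mathcal L_{\pi',0}$. So \eqref{unitary}, applied with $r/2$, also holds for $\mathcal L_{\pi,i\vartheta}$.

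Finally, take $|\vartheta|=r_1$ and consider $\zeta\mapsto\mathcal L^l_{\pi,\zeta\vartheta}$ on the half-disc $\{|\zeta|\leq1,\ \Re\zeta\geq0\}$. Its norm is at most $C\jp e^{-cl}$ on the diameter and at most $C^l$ on the arc. Let $o(\zeta)$ be the harmonic measure of the arc seen from $\zeta$. The two-constants theorem gives
$$\|\mathcal L_{\pi,\zeta\vartheta}^l\|\leq\big(C\jp e^{-cl}\big)^{1-o(\zeta)}C^{l\,o(\zeta)}.$$
Since $o(\zeta)\to0$ as $\zeta\to0$, this is at most $C\jp e^{-cl/2}$ for all small $\zeta>0$, uniformly in $\pi$, $\vartheta$ and $l$. The theorem is proved.
\end{proof}

\end{document}
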